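\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}

\title{Logarithmic corrections for the four-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
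\maketitle

\begin{abstract}
We prove the predicted logarithmic corrections to mean-field behaviour for the nearest-neighbour Ising model on $\Z^4$. As $\eps=\beta_c-\beta\downarrow0$, the susceptibility, the second-moment correlation length and the specific heat are asymptotic to constant multiples of $\eps^{-1}|\log\eps|^{1/3}$, $\eps^{-1/2}|\log\eps|^{1/6}$ and $|\log\eps|^{1/3}$, and the renormalised coupling constant is asymptotic to $32\pi^2/(3|\log\eps|)$. The critical two-point function is asymptotic to a multiple of $\|x\|_2^{-2}$. On $\Z^4$, such results were known only for weakly coupled models. Our main tool is an operator product expansion for the energy, proved with random currents. It turns differentiation in $\beta$ into a flow equation with an ultraviolet cutoff, which we close using the signs of the Ursell functions.
\end{abstract}

\section{Introduction and main results}

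\subsection{Introduction}

Four is the upper critical dimension of the Ising model. The critical exponents take their mean-field values there, but the renormalisation group predicts that the power laws are multiplied by universal fractional powers of logarithms \cite{LK69,WR73,BGZ73}. Our purpose is to prove these predictions for the nearest-neighbour model, in zero field and for $\beta\le\beta_c$.

\smallskip\noindent\emph{Notation.}
The letters $c,C$ denote positive constants whose values may change. The relation $f\lesssim h$ means $f\le Ch$, and $f\sim h$ means $f/h\to1$. For $x\in\Z^4$ we set $|x|=\|x\|_\infty$ and $\Gamma(x)=(1\vee|x|)^{-2}$, and $\Lambda_r=\{x:|x|\le r\}$. Radii are rounded to integers without comment. For a momentum $p$ we write $p^2=\|p\|_2^2$, and $\int_p$ denotes integration over $[-\pi,\pi]^4$ against $\mathrm d^4p/(2\pi)^4$.

\smallskip
Let $J(x)=1$ if $\|x\|_2=1$, and $J(x)=0$ otherwise. For a symmetric kernel $K$, let
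\begin{equation}
\Ec^K_u=\frac12\sum_vK(u-v)\sigma_u\sigma_v .
\end{equation}
The Ising model has spins $\sigma_x=\pm1$ and Hamiltonian $-\sum_u\Ec^J_u$. We write $\la\cdot\ra_\beta$ for its infinite-volume state with free boundary conditions, $\beta_c$ for the critical point, and $\eps=\beta_c-\beta$. Semicolons indicate joint cumulants, and $\sigma_X=\prod_{x\in X}\sigma_x$. The two-point function and the signed Ursell functions are
\begin{equation}
\tau_\beta(x)=\la\sigma_0\sigma_x\ra_\beta,\qquad
V_{2n}(x_1,\dots,x_{2n})=(-1)^{n-1}\la\sigma_{x_1};\dots;\sigma_{x_{2n}}\ra_\beta .
\end{equation}
For a translation-invariant function $f$ of several points, $\overline f$ denotes its sum over all points but the first. For $\beta<\beta_c$, the \emph{susceptibility}, \emph{second-moment correlation length}, \emph{renormalised coupling constant} and \emph{specific heat} are given by
\begin{equation}
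\chi=\sum_x\tau_\beta(x),\qquad
\xi^2=\frac1{8\chi}\sum_x\|x\|_2^2\,\tau_\beta(x),\qquad
g=\frac{\overline{V_4}}{\chi^2\xi^4},\qquad
\mathsf C=\sum_x\la\Ec_0^J;\Ec^J_x\ra_\beta .
\end{equation}
We also write $1/\xi_{\exp}$ for the exponential decay rate of $\tau_\beta$ along an axis.

Aizenman \cite{Aize82} and Aizenman and Graham \cite{AG83} proved that
\begin{equation}\label{eq:AG}
\eps^{-1}\lesssim\chi\lesssim\eps^{-1}|\log\eps| .
\end{equation}
Aizenman and Duminil-Copin \cite{AD21} proved that the scaling limits are Gaussian. As they point out, their method identifies neither the logarithmic corrections nor the limiting covariance. Duminil-Copin and Panis \cite{DP25} obtained $\tau_{\beta_c}(x)\gtrsim|x|^{-2}/\log|x|$, which is within a logarithm of the infrared bound, and deduced that $\xi$ and $\xi_{\exp}$ are $\eps^{-1/2+o(1)}$. Panis \cite{Pani26} recently extended the estimate on $\xi_{\exp}$ to nonzero field, and recorded the logarithmic exponent $1/6$ as a conjecture. None of these results determines the power of a logarithm.

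Much more is known for the \emph{weakly coupled} $\varphi^4$ model on $\Z^4$. Rigorous renormalisation group methods give its critical two-point function \cite{GK85,FMRS87} and its logarithmic corrections \cite{HT87,BBS14,ST16,BSTW17}. These methods start close to the Gaussian fixed point, whereas the Ising model corresponds to infinite coupling. Results at the upper critical dimension without a small parameter include the triviality of the hierarchical Ising model \cite{HHW01} and Hutchcroft's logarithmic corrections for hierarchical and long-range percolation \cite{Hutc22,Hutc25}. In those models the interaction comes with a decomposition into scales, which the nearest-neighbour interaction lacks.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There are constants $\mathsf A,Z_c\in(0,\infty)$ such that, as $\eps=\beta_c-\beta\downarrow0$,
\begin{equation}
\chi\sim\mathsf A\,\frac{|\log\eps|^{1/3}}{\eps},\qquad
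\xi\sim(\mathsf AZ_c)^{1/2}\,\frac{|\log\eps|^{1/6}}{\eps^{1/2}},\qquad
g\sim\frac{32\pi^2}{3|\log\eps|}.
\end{equation}
In each case the relative error is $O(|\log\eps|^{-c})$.
\end{theorem}

The same two constants govern the critical correlations and the specific heat.

\begin{theorem}\label{thm:critical}
As $|x|\to\infty$,
\begin{equation}\label{eq:critical}
\tau_{\beta_c}(x)\sim\frac1{4\pi^2Z_c\|x\|_2^2},\qquad
\la\Ec_0^J;\Ec_x^J\ra_{\beta_c}\sim\frac{\tau_{\beta_c}(x)^2}{2\mathsf A^2(2\log|x|)^{2/3}} .
\end{equation}
As $\eps\downarrow0$,
\begin{equation}\label{eq:heat}
\mathsf C\sim\frac{3}{32\pi^2(\mathsf AZ_c)^2}\,|\log\eps|^{1/3},\qquad
\xi_{\exp}=\eps^{-1/2}|\log\eps|^{1/6+o(1)} .
\end{equation}
\end{theorem}

Together with the Gaussianity proved in \cite{AD21}, the first formula in \eqref{eq:critical} identifies the critical scaling limit as the Gaussian free field. The last formula in \eqref{eq:heat} is the zero-field case of the conjecture in \cite{Pani26}.

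\subsection{The scaling window on the torus}

Liu, Panis and Slade \cite{LPS} proved a plateau for the Ising model on a torus $\mathbb T_r$ of period $r$ when $d>4$. For $d=4$, their Conjecture~1.5 predicts a critical window of width $r^{-2}(\log r)^{-1/6}$, in which the susceptibility has order $r^2(\log r)^{1/2}$. For weakly coupled models, see \cite{MPS23,Park25}.

Theorem~\ref{thm:main} accounts for both powers. Let $\eps=sr^{-2}(\log r)^{-1/6}$ with $s>0$. The torus susceptibility is at most $\chi$ by \cite[Proposition~1.7]{LPS}, so as $r\to\infty$,
\begin{equation}
\chi^{\mathbb T_r}\le\chi\sim\frac{2^{1/3}\mathsf A}{s}\,r^2(\log r)^{1/2},
\qquad
\frac{\overline{V_4}}{\chi^2r^4}\to\frac{32\pi^2(\mathsf AZ_c)^2}{3\cdot2^{1/3}\,s^2}.
\end{equation}
The second quantity is the torus coupling constant of \cite{LPS}, evaluated with infinite-volume correlations. It is therefore of order one precisely on the conjectured scale. We do not prove the conjectured limit law on the torus.

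\subsection{Structure of proof}

We parametrise $\beta<\beta_c$ by the time $t=\log\chi$, which is always assumed large. A dot denotes $\mathrm d/\mathrm dt$, and a subscript indicates the time when this is needed. Let
\begin{equation}
L=\chi^{1/2}=e^{t/2},\qquad Z=\frac{\xi^2}\chi,\qquad\zeta=\frac1{\chi^2}\frac{\mathrm d\chi}{\mathrm d\beta}.
\end{equation}
We use two conventions throughout. First, $f\preceq h$ means $f\le t^Ch$. Second, $\eta$ stands for $t^{-c}$, where $c>0$ may decrease from one occurrence to the next. Thus $\eta$ absorbs constants and powers of $\log t$.

The central step is to show that, seen from a distance, the energy is a multiple of a smeared product of two spins. This is an instance of Wilson's operator product expansion \cite{Wils69}. Let $\pi_\ell$ be the uniform distribution on $\Lambda_{\ell/2}$, and let $K_\ell=\pi_\ell*\pi_\ell$. For a family $X$ of points, let $W(X)$ be the sum over pairings of $X$ of the product of $\Gamma(x-y)$ over the pairs, and let
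\begin{equation}
W_0(X)=\sum_{x\in X}\Gamma(x)\,W\big(\{0\}\cup X\setminus\{x\}\big).
\end{equation}
We call $(m,\ell)$ \emph{admissible} if $(\log t)^2\le m\le(\log t)^{1000}$ and $L^{1/2}\le\ell\le Le^{-m^{11}}$.

\begin{theorem}\label{thm:ope}
Let $(m,\ell)$ be admissible and $K=K_\ell$. There is $\alpha=\alpha(\beta,m,\ell)$, with $0\le\alpha\lesssim1$, such that
\begin{equation}\label{eq:ope}
\big|\la\Ec_0^J-\alpha\Ec_0^K;\sigma_X\ra_\beta\big|\le e^{-m}\,W_0(X)
\end{equation}
for every even set $X$ of at most eight points in $\{x:\ell e^{m^{10}}<|x|\le L^2\}$. If $(m,\ell)$ is admissible at two times which differ by at most $1$, then the two values of $\alpha$ differ by at most $e^{-m/2}$.
\end{theorem}

The error $e^{-m}$ is smaller than every power of $t$, while $\log(L/\ell)$ need only be a power of $\log t$. Both features are essential, since we must resolve effects of relative size $1/t$. They lead to the following one-loop renormalisation group equations.

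\begin{proposition}\label{prop:flow}
For large $t$ and $s\in[t-1,t]$, we have $g>0$ and
\begin{equation}
\dot g=-\Big(\frac3{32\pi^2}+O(\eta)\Big)g^2,\qquad
\frac{\dot Z}Z=O(\eta g),\qquad
\log\frac{\zeta_t}{\zeta_s}=-\Big(\frac{t-s}{32\pi^2}+O(\eta)\Big)g .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first equation gives $1/g=\frac{3t}{32\pi^2}(1+O(t^{-c}))$. The second then reads $\dot Z/Z=O(t^{-1-c})$, so $Z=Z_c(1+O(t^{-c}))$ for some $Z_c\in(0,\infty)$. The third shows that $\log(t^{1/3}\zeta_t)$ varies by $O(t^{-1-c})$ over $[t-1,t]$. Hence $\zeta_t=\mathsf A^{-1}t^{-1/3}(1+O(t^{-c}))$ for some $\mathsf A\in(0,\infty)$. Since $\dot\beta=e^{-t}/\zeta$,
\[
\eps=\int_t^\infty\frac{e^{-s}}{\zeta_s}\,\mathrm ds=\frac{\mathsf A\,t^{1/3}}{\chi}\,(1+O(t^{-c})).
\]
In particular $t=|\log\eps|+O(\log t)$. The three formulas follow, as $\xi^2=Z\chi$.
\end{proof}

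Section~\ref{sec:apriori} collects a priori estimates. Section~\ref{sec:flow} derives Proposition~\ref{prop:flow} and Theorem~\ref{thm:critical} from Theorem~\ref{thm:ope}. The equations there are of Polchinski type \cite{Polc84}, and their truncation by alternating signs is in the spirit of the skeleton inequalities of \cite{BFS83}. As in \cite{Hutc22,Hutc25}, we start from a non-perturbative proof that the coupling tends to zero, here supplied by \cite{AD21}, and then compute the flow to second order.

Section~\ref{sec:currents} proves Theorem~\ref{thm:ope}. It builds on the mixing argument for random currents of \cite{AD21}, which Panis \cite{Pani24} used to prove the convergence of $\zeta$ when $d>4$. We need a much smaller error over a much shorter range of scales than that argument provides.

\section{A priori estimates}\label{sec:apriori}

\subsection{Known results}

We use the Griffiths inequalities freely. The following are due respectively to Newman \cite{Newm75}, Aizenman \cite{Aize82}, Shlosman \cite{Shlo86}, and Camia, Jiang and Newman \cite{CJN23}. Points may be repeated.
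\begin{gather}
\la\sigma_a\sigma_X\ra\le\sum_{x\in X}\tau(a-x)\la\sigma_{X\setminus\{x\}}\ra,\label{eq:newman}\\
V_4(x_1,x_2,x_3,x_4)\le2\tau(x_1-x_2)\tau(x_3-x_4),\label{eq:V4pair}\\
V_{2n}\ge0,\qquad\partial_\beta V_4\ge0.\label{eq:signs}
\end{gather}
The infrared bound \cite{FSS76}, the Messager--Miracle-Sol\'e inequalities and the spectral representation give, for $\beta\le\beta_c$ near $\beta_c$ and for unit vectors $e$,
\begin{gather}
0\le\hat\tau(p)\lesssim p^{-2},\qquad\tau(x)\lesssim\Gamma(x),\qquad|\tau(x+e)-\tau(x)|\lesssim\Gamma(x)^{3/2},\label{eq:IR}\\
\tau(y)\le\tau(x)\quad(|y|\ge4|x|),\qquad
R^{-2}\sum_{x\in\Lambda_R}\tau(x)\lesssim r^{-2}\sum_{x\in\Lambda_r}\tau(x)\quad(1\le r\le R).\label{eq:MMS}
\end{gather}
See \cite[Section~5]{AD21}, in particular Theorem~5.6 and Proposition~5.9, and \cite[(1.17)]{DP25}. By \eqref{eq:IR}, the bubble diagram obeys $\mathsf B=\sum_x\tau(x)^2\lesssim t$. By \cite{Aize82,AG83} and \cite[Proposition~1.11]{LPS},
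\begin{equation}\label{eq:lower}
t^{-1}\lesssim\mathsf B^{-1}\lesssim\zeta\lesssim1,\qquad
\overline{V_4}\gtrsim\chi^4\min\{\zeta,\zeta^2/\mathsf B\}\gtrsim\chi^4t^{-3}.
\end{equation}
The bound on $\overline{V_4}$ is proved in \cite{LPS} on every torus, and we have let the period tend to infinity at fixed $\beta<\beta_c$.

By \cite{DP25}, there is a length $L^\sharp=L^\sharp(\beta)$ such that
\begin{equation}\label{eq:DP}
\tau(x)\lesssim\Gamma(x)e^{-c|x|/L^\sharp}\quad(x\in\Z^4),\qquad
\tau(x)\gtrsim\frac{\Gamma(x)}{\log|x|}\quad(2\le|x|\le L^\sharp).
\end{equation}
Summation gives $L\lesssim L^\sharp\preceq L$, and also $L\lesssim\xi\preceq L$. Since $\tau(ne)\le e^{-n/\xi_{\exp}}$, we have $L\preceq\xi_{\exp}\lesssim L^\sharp$.

Finally, \cite[Theorem~1.3]{AD21} states that if $r\le\xi_{\exp}$ and the points $x_i$ are at mutual distances greater than $r$, then
\begin{equation}\label{eq:ADC}
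V_4(x_1,\dots,x_4)\lesssim\Big(\sum_{x\in\Lambda_r}\tau(x)^2\Big)^{-c}\sum_u\prod_{i=1}^4\tau(x_i-u).
\end{equation}

\subsection{First consequences}

The FKG inequality gives $|\la\sigma_A;\sigma_B\ra|\lesssim\sum_{a\in A,b\in B}\tau(a-b)$ \cite{Lebo72}. A set of boundedly many points of diameter $R$ splits into two groups at distance at least $cR$. So a cumulant of bounded order is $O(e^{-cR/L^\sharp})$ on such a set. Sums of these cumulants, even with a fixed polynomial weight, can therefore be restricted to diameter at most $t^CL$ at a cost $O(L^{-100})$. We call this \emph{truncation}. With \eqref{eq:newman}, it gives
\begin{equation}\label{eq:rough}
\overline{V_{2n}}\preceq\chi^{3n-2}.
\end{equation}

Let $\partial_K\la F\ra=\sum_u\la\Ec_u^K;F\ra$, extended to polynomials in expectations by the Leibniz rule. Thus $\partial_\beta=\partial_J$. For $X=(x_1,\dots,x_{2n})$ and a set $I$ of indices, define
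\[
(fKf')_I(X)=\sum_{u,v}f(X_I,u)K(u-v)f'(v,X_{I^c}),\qquad
(\Lc_Kf)(X)=\sum_{u,v}K(u-v)f(X,u,v).
\]
The formula for a cumulant with a product as one of its entries is
\begin{equation}\label{eq:dK}
\partial_KV_{2n}=\sum_{\{I,I^c\}:\ |I|\text{ odd}}\big(V_{|I|+1}KV_{|I^c|+1}\big)_I-\frac12\Lc_KV_{2n+2}.
\end{equation}

\begin{lemma}\label{lem:cont}
Let $\beta\le\beta'\le\beta_c$, and let $L$ correspond to $\beta$. Then $0\le\tau_{\beta'}-\tau_\beta\preceq L^{-2}$. If $\{a,b\}$ and $\{x,y\}$ are at distance $r\ge1$, then
\[
|\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra_{\beta'}-\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra_\beta|\preceq L^{-2}r^{-2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dK} and \eqref{eq:signs}, $0\le\partial_\beta\tau\le\tau*J*\tau\lesssim\log\chi$. Also $\partial_\beta V_4(a,b,x,y)$ lies between $0$ and a sum of four terms such as $\sum_u(\tau*J)(a-u)V_4(u,b,x,y)$. By \eqref{eq:V4pair}, this term is at most $2(\tau*J*\tau)(a-x)\tau(b-y)\lesssim r^{-2}\log\chi$. Now use
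\begin{equation}\label{eq:cov}
\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra=\tau(a-x)\tau(b-y)+\tau(a-y)\tau(b-x)-V_4(a,b,x,y)
\end{equation}
and integrate, using \eqref{eq:AG}.
\end{proof}

We need a simple variant of the regular scales of \cite{AD21}. Let $\phi(r)=\max\{r^{-17/8},r^{-15/8}\}$.

\begin{lemma}\label{lem:regular}
For $L^{1/3}\le r\le L/t$ there are $\rho,z$, with $r\preceq\rho\preceq r$ and $1\preceq z\lesssim1$, such that
\begin{equation}\label{eq:regular}
\tau(x)\le z\rho^{-2}\phi\big((1\vee|x|)/\rho\big)\quad(x\in\Z^4),\qquad\tau(x)\ge z\rho^{-2}\quad(|x|\le\rho/4).
\end{equation}
We call $\rho$ a \emph{regular scale near $r$}.
\end{lemma}

\begin{proof}
Let $x^*\ne0$ maximise $|x|^2\tau(x)\min\{|x|/r,r/|x|\}^{1/8}$, and set $\rho=|x^*|$, $z=\rho^2\tau(x^*)$. The maximum is at least $c/t$ by \eqref{eq:DP}, and $z\lesssim1$ by \eqref{eq:IR}. This gives the bounds on $\rho$ and $z$. Maximality gives the upper bound in \eqref{eq:regular}, which is trivial at $x=0$. The lower bound follows from \eqref{eq:MMS}.
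\end{proof}

Let $z_*=\max\{|x|^2\tau(x):|x|\ge4L^{1/4}\}$, so that $1\preceq z_*\lesssim1$.

\begin{lemma}\label{lem:tree}
If the points $x_i$ are at mutual distances greater than $L^{1/4}$, then
\begin{equation}\label{eq:tree}
V_4(x_1,\dots,x_4)\le\eta z_*^{-2}\sum_u\prod_{i=1}^4\tau(x_i-u).
\end{equation}
If $\rho$ is a regular scale, $|y|=\rho/8$, $|a|,|b|\le|y|/4$ and $|a-b|\ge L^{1/3}$, then
\begin{equation}\label{eq:tree2}
V_4(a,b,y,-y)\le\eta\log(\rho/|a-b|)\,\tau(y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:MMS}, $\sum_{\Lambda_r}\tau\gtrsim z_*r^2$ for some $r\ge L^{1/4}$, and hence for all $1\le r\le L^{1/4}$. Let $B_i$ be the sum of $\tau^2$ over the $i$th dyadic shell. The Cauchy--Schwarz inequality gives $z_*\lesssim\sum_{i\le j}4^{i-j}B_i^{1/2}$, and so $z_*^2\lesssim\sum_{i\le j}4^{i-j}B_i$, whenever $2^j\le L^{1/4}$. Summation over $j$ shows that the truncated bubble in \eqref{eq:ADC}, for $r=L^{1/4}$, is at least $cz_*^2t$. We may assume that the exponent in \eqref{eq:ADC} is at most $1$, and \eqref{eq:tree} follows since $z_*\lesssim1$.

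For \eqref{eq:tree2} we split the sum in \eqref{eq:tree}. When $|u|\le|y|/2$, we have $\tau(u\pm y)\lesssim z\rho^{-2}\le\tau(y)$. The sum of $\tau(a-u)\tau(b-u)$ over these $u$ is at most a multiple of $z_*^2\log(\rho/|a-b|)+L^{1/2}|a-b|^{-2}$, and the second term is negligible. When $|u|>|y|/2$, we have $\tau(a-u)\tau(b-u)\lesssim z_*^2|u|^{-4}$, and \eqref{eq:regular} bounds the contribution by a multiple of $z_*^2(z\rho^{-2})^2$.
\end{proof}

\section{The flow: Proof of Proposition~\ref{prop:flow} and Theorem~\ref{thm:critical}}\label{sec:flow}

In this section we assume Theorem~\ref{thm:ope}. We set
\begin{equation}
\Phi_{2n}=\frac{V_{2n}}{\chi^{3n-2}},\qquad D=\frac\tau\chi,\qquad\lambda=\overline{\Phi_4}=Z^2g .
\end{equation}
By \eqref{eq:lower} and \eqref{eq:rough}, $\overline{\Phi_{2n}}\preceq1$, and each of $\lambda,g,Z$ lies between $t^{-C}$ and $t^C$.

\subsection{Flow equations}

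An \emph{$m$-error} is a function $f$ such that $\overline{|f|(1+\diam/L)^q}=O(e^{-m/3})$ for every fixed $q$. We write $*_j$ for convolution in the $j$th variable.

\begin{lemma}\label{lem:hierarchy}
Let $(m,\ell)$ be admissible, $K=K_\ell$ and $\kappa=\alpha/\zeta$. Up to $m$-errors,
\begin{align}
\dot D&=-D+\kappa D*D-\tfrac12\kappa\chi^2\Lc_K\Phi_4,\label{eq:flowD}\\
\dot\Phi_{2n}&=-(n-2)\Phi_{2n}+\sum_{j=1}^{2n}(\kappa D-\delta_0)*_j\Phi_{2n}+\kappa\Tc_{2n}-\tfrac12\kappa\chi^2\Lc_K\Phi_{2n+2}\quad(n=2,3,4).\label{eq:flowPhi}
\end{align}
Here $\Tc_4=0$, $\Tc_6$ is the sum of $(\Phi_4K\Phi_4)_I$ over the ten partitions into two triples, and $\Tc_8=\sum_{|I|=3}(\Phi_4K\Phi_6)_I$.
\end{lemma}

\begin{proof}
By translation invariance, the sum $\overline{|\partial_\beta V_{2n}-\alpha\partial_KV_{2n}|}$ is at most
\[
\sum_{x_1,\dots,x_{2n}}\big|\la\Ec^J_0-\alpha\Ec_0^K;\sigma_{x_1};\dots;\sigma_{x_{2n}}\ra\big|.
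\]
We truncate to $X\subset\Lambda_{t^CL}$, where a polynomial weight costs a factor $t^C$. The cumulant is a linear combination of the covariances $\la\Ec^J_0-\alpha\Ec^K_0;\sigma_{X_I}\ra$, with coefficients $O(W(X_{I^c}))$. It is always $O(W_0(X))$, by \eqref{eq:newman} and the bound $K*\Gamma\lesssim\Gamma$. If $X$ avoids $\Lambda_R$, where $R=\ell e^{m^{10}}$, then it is $O(e^{-m}W_0(X))$ by \eqref{eq:ope}. The sum is therefore $\preceq(e^{-m}+R^2/L^2)\chi^{3n-1}\preceq e^{-m}\chi^{3n-1}$.

Now use $\mathrm d/\mathrm dt=(\zeta\chi)^{-1}\partial_\beta$, \eqref{eq:lower} and \eqref{eq:dK}. In the terms of \eqref{eq:dK} where $I$ or $I^c$ is a singleton, we replace $K*D$ by $D$. This creates an $m$-error, since $\sum_x|K*D-D|\preceq\ell/L$ by \eqref{eq:IR}.
\end{proof}

The next lemma gives the leading behaviour of the two-point function.

\begin{lemma}\label{lem:D}
If in addition $\log(L/\ell)\le m^{13}$, then $\kappa=1+O(\eta)$ and, pointwise up to an $m$-error,
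\begin{equation}\label{eq:Dflow}
\dot D=-D+(1+O(\eta))\,D*D .
\end{equation}
Moreover, uniformly in $p$,
\begin{equation}\label{eq:Dhat}
g\le\eta,\qquad\frac{\mathrm d}{\mathrm dt}\log\xi^2=1+O(\eta),\qquad\hat D(p)=\frac1{1+\xi^2p^2}+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Consider $\chi^2\Lc_K\Phi_4(0,x)=\chi^{-2}\sum_{u,v}K(u-v)V_4(0,x,u,v)$. By \eqref{eq:V4pair}, the summand is at most $2D(u)K(u-v)D(v-x)$. Since $D,K\lesssim L^{-2}$, the quadruples with two points within distance $L^{1/4}$ have total mass $O(1/L)$, and give an $m$-error. By \eqref{eq:tree}, the others contribute at most $\eta z_*^{-2}(\tau*K*\tau)(0)\,(D*D)(x)$. Since $(\pi_\ell*\tau)(y)\lesssim z_*(\ell\vee|y|)^{-2}$, truncation gives $(\tau*K*\tau)(0)\lesssim z_*^2m^{13}$. Thus $0\le\chi^2\Lc_K\Phi_4\le\eta D*D$ up to an $m$-error. Summation of \eqref{eq:flowD} over $x$ now gives $\kappa=1+O(\eta)$, and \eqref{eq:Dflow} follows.

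Similarly, \eqref{eq:tree} and \eqref{eq:V4pair} give $\lambda\le\eta z_*^{-2}$. By Chebyshev's inequality, $\chi\le2\sum_{\Lambda_{4\xi}}\tau\lesssim z_*\xi^2$. Hence $g=\lambda\chi^2/\xi^4\le\eta$. The second moment of \eqref{eq:Dflow} gives the formula for $\xi$.

Let $\vartheta=1-\hat D(p)$ and $\vartheta_0=\xi^2p^2/(1+\xi^2p^2)$. The function $1-\cos(p\cdot x)$ is nonnegative and at most $C\vartheta_0(1+|x|/\xi)^2$. So $\vartheta\lesssim\vartheta_0$, and testing \eqref{eq:Dflow} against this function gives $\dot\vartheta=\vartheta(1-\vartheta)+O(\eta\vartheta_0)$. The same equation holds for $\vartheta_0$. Hence $q=\vartheta/\vartheta_0-1$ obeys
\[
\dot q=-\vartheta q+O(\eta).
\]
Let $T=(\log t)^2$, and suppose that $L^2p^2\le e^{T/2}$. At time $t-T$, Taylor expansion and lattice symmetry give $|q|\preceq e^{-T/2}$. Since $\vartheta\ge0$, it follows that $|q|\le\eta$ at time $t$. If instead $L^2p^2>e^{T/2}$, then $\hat D(p)$ and $(1+\xi^2p^2)^{-1}$ are both $O(e^{-T/2})$, by \eqref{eq:IR}.
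\end{proof}

\subsection{Upper bounds}

The equation for $\Phi_{2n}$ involves $\Phi_{2n+2}$, but with a negative sign. Dropping this term gives upper bounds. These then control the dropped term in a second pass through the equations, with a coarser cutoff. Accordingly, we fix $t$ and define, for $i=0,1,2$,
\begin{equation}
m_0=(\log t)^2,\qquad m_{i+1}=m_i^{15},\qquad\ell_i=L_te^{-m_i^{12}},\qquad K_i=K_{\ell_i},\qquad t_i=t-\tfrac1{100}m_i .
\end{equation}
Lemmas~\ref{lem:hierarchy} and \ref{lem:D} apply with $(m_i,\ell_i)$ at every time in $[t_i,t]$. By \eqref{eq:Dhat},
\begin{equation}\label{eq:scales}
\xi_s^2=(1+O(\eta))e^{s-t}\xi^2\quad(s\in[t_2,t]),\qquad\xi_{t_i}\le e^{-2m_0}\ell_{i-1}\quad(i=1,2).
\end{equation}
Quantities without a time index are evaluated at $t$. The linear part of \eqref{eq:flowPhi} is solved by the convolution exponential
\[
P_{s,s'}=\exp_*\Big(\int_s^{s'}(D_r-\delta_0)\,\mathrm dr\Big)\qquad(t_2\le s\le s'\le t).
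\]
This is a compound Poisson probability distribution, and $P_{s,s'}\ge e^{s-s'}\delta_0$. By \eqref{eq:Dhat},
\begin{equation}\label{eq:Phat}
\hat P_{s,s'}(p)=(1+O(\eta))\frac{1+\xi_s^2p^2}{1+\xi_{s'}^2p^2},\qquad
\frac18\sum_x\|x\|_2^2P_{s,s'}(x)=\int_s^{s'}\xi_r^2\,\mathrm dr\lesssim\xi^2 .
\end{equation}
We write $P^\otimes f$ for the convolution of $f$ with $P$ in every variable. For translation-invariant functions of at most eight points, and for $s\in[t_i,t]$, we define the norms
\begin{equation}
\|f\|=\overline{|f|(1+\diam/\xi)^2},\qquad
\|f\|_{i,s}=\inf\big\{\|\Psi\|:\ \Psi\ge0,\ |f|\le P_{t_i,s}^\otimes\Psi\big\}.
\end{equation}
Convolution of one variable with a probability distribution of second moment $O(\xi^2)$ is bounded for $\|\cdot\|$, and it commutes with $P^\otimes$. Therefore
\begin{equation}\label{eq:norms}
\begin{gathered}
\|f\|\lesssim\|f\|_{i,s}\le e^{8(s-t_i)}\|f\|,\qquad\|f\|_{1,s}\lesssim\|f\|_{2,s},\qquad\|P_{s,s'}^\otimes f\|_{i,s'}\le\|f\|_{i,s},\\
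\|D_s*_jf\|_{i,s}\lesssim\|f\|_{i,s},\qquad\|(fK_if')_I\|_{i,s}\lesssim\|f\|_{i,s}\|f'\|_{i,s}.
\end{gathered}
\end{equation}
In particular, an $m_i$-error has $\|\cdot\|_{i,s}$ norm at most $e^{-m_i/4}$.

Applying $\Lc_K$ multiplies this norm by at most $\|P_{t_i,s}*K*P_{t_i,s}\|_\infty\le\int_p\hat K\hat P_{t_i,s}^2$. We have $0\le\hat K_\ell\le1$ and $\int_p\hat K_\ell\lesssim\ell^{-4}$. By \eqref{eq:Phat}, for $\ell\le\xi_s/2$ the integral is thus at most a multiple of $\xi_s^{-4}(\log(\xi_s/\ell)+\xi_{t_i}^4/\ell^4)$. With \eqref{eq:scales}, this gives
\begin{equation}\label{eq:loop}
\chi_s^2\,\|\Lc_{K_{i-1}}f\|_{i,s}\lesssim m_iZ^{-2}\|f\|_{i,s}\qquad(i=1,2,\ s\in[t_{i-1},t]).
\end{equation}
With the cutoff $K_i$, Duhamel's formula for \eqref{eq:flowPhi} reads
\begin{equation}\label{eq:duhamel}
\begin{gathered}
\Phi_{2n}(s)=e^{-(n-2)(s-t_i)}P_{t_i,s}^\otimes\Phi_{2n}(t_i)+\int_{t_i}^se^{-(n-2)(s-r)}P_{r,s}^\otimes R_{2n}(r)\,\mathrm dr,\\
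R_{2n}=(\kappa-1)\sum_jD*_j\Phi_{2n}+\kappa\Tc_{2n}-\tfrac12\kappa\chi^2\Lc_{K_i}\Phi_{2n+2}+(m_i\text{-error}),
\end{gathered}
\end{equation}
where all terms of $R_{2n}(r)$ are evaluated at time $r$.

\begin{lemma}\label{lem:upper}
For $s\in[t_1,t]$ we have $\lambda_s=(1+O(\eta))\lambda$, and $\|\Phi_{2n}(s)\|_{2,s}\lesssim\lambda^{n-1}$ for $n=2,3,4$.
\end{lemma}

\begin{proof}
Let $T=t-t_2$, $\lambda_*=\lambda_{t-T}$ and $a_n(s)=\|\Phi_{2n}(s)\|_{2,s}$. By \eqref{eq:signs}, we obtain an upper bound on $|\Phi_{2n}|=\Phi_{2n}$ if we drop the term $\Lc_{K_2}\Phi_{2n+2}$ from \eqref{eq:duhamel} with $i=2$. By \eqref{eq:norms},
\[
a_n(s)\le e^{-(n-2)(s-t_2)}\|\Phi_{2n}(t_2)\|+\int_{t_2}^se^{-(n-2)(s-r)}\big(\eta a_n(r)+2\|\Tc_{2n}(r)\|_{2,r}+e^{-m_2/4}\big)\mathrm dr .
\]
Here $\|\Tc_6\|_{2,r}\lesssim a_2^2$ and $\|\Tc_8\|_{2,r}\lesssim a_2a_3$. Truncation at time $t_2$ gives $\|\Phi_4(t_2)\|\le2\lambda_*$ and $\|\Phi_{2n}(t_2)\|\preceq1$. Since $\eta T\to0$, Gronwall's inequality gives successively
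\[
a_2(s)\lesssim\lambda_*,\qquad a_3(s)\lesssim\lambda_*^2+t^Ce^{-(s-t_2)},\qquad a_4(s)\lesssim\lambda_*^3+t^Ce^{-(s-t_2)} .
\]
For $s\ge t_1$ the exponential terms are negligible, because $\lambda_*\succeq1$.

It remains to compare $\lambda_*$ with $\lambda$. Summation of \eqref{eq:flowPhi} with the cutoff $K_0$ gives
\begin{equation}\label{eq:lambda}
\dot\lambda=4(\kappa-1)\lambda-\tfrac12\kappa\chi^2\,\overline{\Lc_{K_0}\Phi_6}+O(e^{-m_0/3}).
\end{equation}
Hence $\dot\lambda\le\eta\lambda$. By \eqref{eq:loop}, the middle term is $O(m_1Z^{-2}\lambda_*^2)$, and $Z^{-2}\lambda_*\lesssim g_{t-T}\le\eta$. Hence also $|\dot\lambda_t|\le\eta\lambda_{t-T}$. The argument so far applies, with the same numbers $m_i$, at every final time $s\in[t/2,t]$. Thus
\[
\dot\lambda_s\le\eta\lambda_s,\qquad|\dot\lambda_s|\le\eta\lambda_{s-T}\qquad(s\in[t/2,t]).
\]
Suppose that $\lambda_{s-T}>2\lambda_s$ for some $s\in[t_2,t]$. Then $\frac12\lambda_{s-T}\le\int_{s-T}^s|\dot\lambda|\le2\eta T\lambda_{s-2T}$, so $\lambda_{s-2T}>2\lambda_{s-T}$. After $(\log t)^2$ iterations this contradicts $t^{-C}\le\lambda\le t^C$. Therefore $\lambda_*\le2\lambda$, and $|\dot\lambda_s|\le\eta\lambda_s$ on $[t_2,t]$.
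\end{proof}

\subsection{Proof of Proposition~\ref{prop:flow}}

Let $\Psi=\Phi_4(t_1)$ and $P_s=P_{t_1,s}$. We use \eqref{eq:duhamel} with $i=1$, now keeping every term. By Lemma~\ref{lem:upper}, \eqref{eq:loop} and $g\le\eta$, for $n=2,3$ we have
\[
\|R_{2n}(s)-\Tc_{2n}(s)\|_{1,s}\le\eta\lambda^{n-1}\qquad(s\in[t_1,t]).
\]
For $n=2$ this gives
\begin{equation}\label{eq:Phi4}
\|\Phi_4(s)-P_s^\otimes\Psi\|_{1,s}\le\eta\lambda .
\end{equation}
We insert \eqref{eq:Phi4} into $\Tc_6$. For $n=3$, the initial term in \eqref{eq:duhamel} has norm $O(e^{t_1-t}\lambda^2)$ at time $t$. Hence
\begin{equation}\label{eq:Phi6}
\Big\|\Phi_6(t)-P_t^\otimes\sum_{\{I,I^c\}}(\Psi\Pi\Psi)_I\Big\|_{1,t}\le\eta\lambda^2,
\qquad\Pi=K_1*\int_{t_1}^te^{s-t}P_s*P_s\,\mathrm ds,
\end{equation}
where the sum is over the ten partitions into triples. With $y=\xi^2p^2$ and $b=e^{t_1-t}$, it follows from \eqref{eq:scales} and \eqref{eq:Phat} that
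\[
\hat\Pi=(1+O(\eta))\hat K_1\int_b^1\Big(\frac{1+by}{1+ry}\Big)^2\mathrm dr=(1+O(\eta))\hat K_1\hat P_t .
\]

We now evaluate the terms $\Lc_{K_0}\Phi_4$ and $\Lc_{K_0}\Phi_6$. Define
\[
\mathsf b_j=\xi^4\int_p\frac{\hat K_0(p)}{(1+\xi^2p^2)^j}.
\]
Then $\mathsf b_2\le m_0^{13}$. Since $\hat K_0(p)=1-O(\ell_0^2p^2)$,
\begin{equation}\label{eq:b3}
\mathsf b_3=\int_{\R^4}\frac1{(1+p^2)^3}\frac{\mathrm d^4p}{(2\pi)^4}+O(\eta)=\frac1{32\pi^2}+O(\eta).
\end{equation}
We claim that
\begin{align}
\chi^2\,\overline{\Lc_{K_0}\Phi_4}&=g\,(\mathsf b_2+O(\eta)),\label{eq:L4}\\
\frac{\chi^2}8\sum_x\|x\|_2^2\,(\Lc_{K_0}\Phi_4)(0,x)&=2\xi^2g\,(\mathsf b_2+O(\eta)),\label{eq:L4x}\\
\chi^2\,\overline{\Lc_{K_0}\Phi_6}&=\lambda g\,(4\mathsf b_2+6\mathsf b_3+O(\eta)).\label{eq:L6}
\end{align}
By \eqref{eq:loop}, the errors in \eqref{eq:Phi4} and \eqref{eq:Phi6} contribute only to the $O(\eta)$ terms. Let $\hat\Psi(p)$ be the Fourier transform of $\Psi$ at momenta $(p,-p,0,0)$. The main terms in \eqref{eq:L4} and \eqref{eq:L6} are
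\[
\chi^2\int_p\hat K_0\hat P_t^2\hat\Psi
\qquad\text{and}\qquad
4\chi^2\,\hat\Pi(0)\hat\Psi(0)\int_p\hat K_0\hat P_t^2\hat\Psi+6\chi^2\int_p\hat K_0\hat P_t^2\hat\Pi\hat\Psi^2 .
\]
Indeed, the two points contracted by $K_0$ lie in the same triple for four partitions, and in different triples for six.

Up to truncation, $\Psi$ is supported on diameters at most $t^C\xi_{t_1}$. So by \eqref{eq:scales}, for $\|p\|_2\le e^{m_0}/\ell_0$ the functions $\hat\Psi$, $\hat K_1$ and $\hat P_t$ equal $\lambda$, $1$ and $(1+\xi^2p^2)^{-1}$, up to factors $1+O(\eta)$. For larger $p$ we have $\hat P_t\lesssim e^{-2m_0}\ell_0^2/\xi^2$, and these momenta are negligible since $\int_p\hat K_0\lesssim\ell_0^{-4}$. This proves \eqref{eq:L4} and \eqref{eq:L6}.

For \eqref{eq:L4x}, note that $\Lc_{K_0}P_t^\otimes\Psi$ is the convolution of $P_t*P_t$ with a nonnegative function which, up to truncation, has range $t^C\xi_{t_1}$. Since $\frac18\sum_x\|x\|_2^2P_t(x)=(1+O(\eta))\xi^2$, the claim follows from \eqref{eq:L4}.

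From now on $\kappa$ refers to the cutoff $K_0$. The $m_0$-errors are negligible because $g,\lambda\succeq1$. The sum of \eqref{eq:flowD} over $x$, together with \eqref{eq:L4}, gives
\begin{equation}\label{eq:kappa}
\kappa=1+\tfrac12g\,\mathsf b_2+O(\eta g).
\end{equation}
The second moment of \eqref{eq:flowD}, together with \eqref{eq:L4x}, gives
\[
\frac{\mathrm d}{\mathrm dt}\log\xi^2=-1+2\kappa-g\,\mathsf b_2+O(\eta g)=1+O(\eta g).
\]
This is the equation for $Z$. By \eqref{eq:lambda} and \eqref{eq:L6},
\[
\dot\lambda/\lambda=2g\,\mathsf b_2-2g\,\mathsf b_2-3g\,\mathsf b_3+O(\eta g).
\]
With \eqref{eq:b3} and $g=\lambda/Z^2$, this is the equation for $g$.

Finally, since \eqref{eq:Phi4} holds at every $s\in[t-1,t]$, so does \eqref{eq:kappa}, with the same kernel $K_0$ and with $\mathsf b_2$ evaluated at $\xi_s$. We have $g_s=(1+O(\eta))g$, and $\partial\mathsf b_2/\partial\log\xi^2=2\mathsf b_3$ at fixed $K_0$. Hence $\log(\kappa_t/\kappa_s)=(t-s)g\,\mathsf b_3+O(\eta g)$. Now $\zeta=\alpha/\kappa$, where $\alpha\gtrsim1/t$ and, by Theorem~\ref{thm:ope}, $|\alpha_t-\alpha_s|\le e^{-m_0/2}$. This gives the equation for $\zeta$. \qed

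\subsection{Proof of Theorem~\ref{thm:critical}}

\emph{The two-point function.}
Let $f\in C_c^\infty(\R^4)$ be nonnegative, let $r$ be large, and set $S(t)=r^{-2}\sum_xf(x/r)\tau_t(x)$. Fix $M\ge2$ and let $s_0=\log(Mr^2)$. By \eqref{eq:Dhat}, Parseval's identity and $Z\to Z_c$,
\[
\lim_{r\to\infty}S(s_0)=\int_{\R^4}\frac{\hat f(p)}{M^{-1}+Z_cp^2}\frac{\mathrm d^4p}{(2\pi)^4}.
\]
Let $s_1=s_0+C_2\log\log r$. If $C_2$ is large, then $S(\infty)-S(s_1)\to0$ by Lemma~\ref{lem:cont}. For $t\in[s_0,s_1]$, we use \eqref{eq:Dflow} and $\hat\tau\lesssim\min\{\chi,p^{-2}\}$ to get
\[
0\le\dot S\lesssim\frac{r^2}\chi\log\frac\chi{r^2}+\frac\chi{r^2}\,e^{-(\log t)^2/3}.
\]
So $S(s_1)-S(s_0)\lesssim M^{-1}\log M+o(1)$. Letting $M\to\infty$, we conclude that $x\mapsto r^2\tau_{\beta_c}(\lfloor rx\rfloor)$ converges as a distribution to $(4\pi^2Z_c\|x\|_2^2)^{-1}$. By the gradient bound in \eqref{eq:IR}, the convergence is locally uniform away from the origin.

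\smallskip\noindent\emph{The energy.}
Given a distant point $x$, choose $t$ so that $|x|=Le^{-m_0}$. We apply \eqref{eq:ope} with $K=K_0$, first at $0$ and then at $x$:
\[
\la\Ec_0^J;\Ec_x^J\ra=\alpha^2\la\Ec_0^K;\Ec_x^K\ra+O(e^{-m_0}|x|^{-4}).
\]
By Lemma~\ref{lem:cont} and the previous paragraph, $\tau(x)\sim\tau_{\beta_c}(x)$ and $z_*\gtrsim1$. By \eqref{eq:tree}, $V_4(0,b,x,x+b')\le\eta|x|^{-4}$ when $\ell_0/t\le|b|,|b'|\le\ell_0$. The remaining pairs $(b,b')$ have $K\otimes K$ measure $o(1)$, and for them $V_4\lesssim|x|^{-4}$. So \eqref{eq:cov} gives $\la\Ec_0^K;\Ec_x^K\ra\sim\frac12\tau_{\beta_c}(x)^2$. Also $\alpha=\kappa\zeta\sim\mathsf A^{-1}(2\log|x|)^{-1/3}$.

This proves the second formula of \eqref{eq:critical} at time $t$. By Lemma~\ref{lem:cont}, it holds uniformly at all later times, including at $\beta_c$. To obtain $\mathsf C$, we sum it over $|x|\le Le^{-m_0}$, using
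\[
2\pi^2\int_0^{t/2}\frac{(2u)^{-2/3}\,\mathrm du}{2\mathsf A^2(4\pi^2Z_c)^2}=\frac{3\,t^{1/3}}{32\pi^2(\mathsf AZ_c)^2}.
\]
By \eqref{eq:cov} and \eqref{eq:DP}, the remaining $x$ contribute $O(m_0)$.

\smallskip\noindent\emph{The decay rate.}
By the spectral representation, $n\mapsto\sum_{x:x_1=n}\tau(x)$ is a mixture of exponentials $e^{-a|n|}$ with $a\ge1/\xi_{\exp}$. Hence $\xi\lesssim\xi_{\exp}$. Conversely, let $M_q=\xi^{-q}\sum_xx_1^qD(x)$. For even $q\ge4$, \eqref{eq:Dflow} gives
\[
\dot M_q\le-\big(\tfrac q2-1-o(1)\big)M_q+C_q\sum_{j=2}^{q-2}M_jM_{q-j}+o(1).
\]
By induction, every $M_q$ is bounded. The lower bound in \eqref{eq:DP} then gives $(L^\sharp)^{q+2}/t\le C_q\chi\xi^q$. Since $q$ is arbitrary, $\xi_{\exp}\lesssim L^\sharp\le\xi\,t^{o(1)}$. \qed

\section{Mixing of currents: Proof of Theorem~\ref{thm:ope}}\label{sec:currents}

The covariance $\la\sigma_0\sigma_b;\sigma_X\ra$ is the weight of two random currents which avoid each other. We show that a single current has nearly independent parts on the two sides of a wide annulus. We then show that avoidance is essentially an intersection of local events, each of which is likely. Inclusion--exclusion gives the factorisation.

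We work in a box $\Lambda_N$ with free boundary conditions. We take $N$ so large that correlations of at most ten spins in $\Lambda_{L^2}$ are within $L^{-200}$ of their limits, and do not mention this error again. On any subgraph, the two-point function is at most $\tau$.

\subsection{Currents and backbones}

A current $\n$ on a finite graph $\Gc$ assigns a nonnegative integer to each edge, and is regarded as a multigraph. Its set of sources $\partial\n$ consists of the vertices of odd degree. With $w(\n)=\prod_e\beta^{\n_e}/\n_e!$, let
\[
\mathcal Z_\Gc=\sum_{\partial\n=\varnothing}w(\n),\qquad
\Q^A_\Gc[F]=\frac1{\mathcal Z_\Gc}\sum_{\partial\n=A}w(\n)F(\n),\qquad\Q^{A,B}=\Q^A\otimes\Q^B .
\]
The measure $\Q^A_\Gc$ has total mass $\la\sigma_A\ra_\Gc$. We omit $\Gc$ when it is $\Lambda_N$, and abbreviate $\{x,y\}$ to $xy$ and $\{x\}\cup Y$ to $xY$.

We use the switching principle in the following form (see \cite{Aize82} and \cite[Lemma~2.1]{ADTW19}). Let $\mathbf k$ be a sub-multigraph of $\n+\n'$, chosen as a function of $\n+\n'$. Moving each edge of $\mathbf k$ from the current that contains it to the other one preserves weights, and replaces both source sets by their symmetric differences with $\partial\mathbf k$. The currents may live on different graphs, provided $\mathbf k$ uses only common edges. One consequence is that
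\begin{equation}\label{eq:U4}
V_4(a,x,b,y)=2\Q^{ax,by}[a\leftrightarrow b],
\end{equation}
where connections always refer to the sum of the two currents.

Next we recall the backbone exploration \cite{Aize82,AF86}. From its present position, it examines the incident unexamined edges in a fixed order until it finds one with an odd value, and then moves along that edge. It ends when there is no such edge. Started from a source, it ends at another source, and its walk is called a \emph{backbone}. We repeat this from the remaining sources, in order of distance from the origin, until all sources are paired.

Let $\gamma$ be a possible history of an exploration from $x$, stopped at $v$, with $|\gamma|$ steps and examined edge set $\bar\gamma$. For $F$ depending only on the unexamined edges,
\begin{equation}\label{eq:backbone}
\Q_\Gc^A[\mathbf 1_\gamma F]=\varrho_\Gc(\gamma)\,\Q^{A\Delta\{x\}\Delta\{v\}}_{\Gc\setminus\bar\gamma}[F],\qquad
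\varrho_\Gc(\gamma)=(\tanh\beta)^{|\gamma|}(\cosh\beta)^{|\bar\gamma|}\frac{\mathcal Z_{\Gc\setminus\bar\gamma}}{\mathcal Z_\Gc}.
\end{equation}
Take $A=\{x\}\Delta\{v\}$ and $F=1$. This shows that, for any stopping rule, the histories which stop at $v$ have total weight $\sum\varrho_\Gc(\gamma)\le\tau(x-v)$. Iteration gives the \emph{chain rule}: the measure of the event that the backbones realise a given pairing, and visit given vertices in a given order, is at most the corresponding product of two-point functions.

Let $M_r=r^2/t^{C_1}$. We call a history \emph{$r$-fast} if it is stopped on first reaching distance $r$ from its start, and has at most $8M_r$ steps. A history which reaches distance $r$ and is not $r$-fast visits at least $M_r$ vertices on the way.

\begin{lemma}\label{lem:fast}
If $C_1$ is large and $L^{1/4}\le r\le L$, then on any subgraph the $r$-fast histories from a given vertex have total weight at most $L^{-200}$.
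\end{lemma}

\begin{proof}
The ratio of partition functions in \eqref{eq:backbone} is nonincreasing in $\beta$, by the Griffiths inequalities. So $\partial_\beta\log\varrho_\Gc(\gamma)\lesssim|\gamma|$. With $\beta'=\beta-1/M_r$, the total weight is therefore at most $C\sum_{|y|=r}\tau_{\beta'}(y)$. By \eqref{eq:AG} and \eqref{eq:DP}, $L^\sharp(\beta')\le t^CM_r^{1/2}$ with $C$ independent of $C_1$. This is at most $r/t^2$ for large $C_1$, and \eqref{eq:DP} completes the proof.
\end{proof}

\subsection{Crossings of annuli}

The annulus $\Ac(r,r')$ consists of the edges of $\Lambda_{r'}$ which are not edges of $\Lambda_r$. Its \emph{inside} is the edge set of $\Lambda_r$, and its \emph{outside} is the set of edges not in $\Lambda_{r'}$. A \emph{crossing cluster} of a current is a connected component of its restriction to the annulus which meets both boundary spheres.

We divide an annulus into three \emph{thirds} with equal ratios of radii. A pair $(\n,\n')$ with no sources in $\{r\le|x|\le r'\}$ is \emph{tame} in $\Ac(r,r')$ if
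\begin{enumerate}
\item[(i)] no backbone of $\n$ or $\n'$ crosses a third twice, and
\item[(ii)] every crossing cluster of $\n+\n'$ in the middle third contains a vertex of a backbone.
\end{enumerate}
For a tame pair, (i) implies that a backbone can meet the middle third only during a crossing of the whole annulus, and that it makes at most one such crossing. By (ii), every crossing cluster of the annulus contains such a crossing. Hence the number of crossing clusters is at most the number of backbones which join an inner source to an outer source.

\begin{lemma}\label{lem:tame}
Let $L^{1/3}\le r$ and $tr\le r'\le L$. Let $A,B\subset\Lambda_{L^2}$ be even sets of at most eight points, none in $\{r\le|x|\le r'\}$. Then
\[
\Q^{A,B}[\text{not tame in }\Ac(r,r')]\preceq(r/r')^{2/3}\,W(A)W(B).
\]
\end{lemma}

\begin{proof}
Let $\Ac(s,s')$ be one of the thirds, so $(s/s')^2=(r/r')^{2/3}$. Let $U=\{2s\le|u|\le4s\}$ and $U'=\{s'/4\le|v|\le3s'/4\}$. Events of measure $L^{-100}$ may be ignored, since $W(A)W(B)\gtrsim L^{-32}$.

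We start with (i). A backbone visits each vertex at most five times. We apply Lemma~\ref{lem:fast} at each visit to the spheres of radii $3s$ and $s'/2$. By a union bound, we may assume that every crossing by a backbone visits at least $M_s$ vertices of $U$ and at least $M_{s'/4}$ vertices of $U'$, in the order in which it meets these sets.

Suppose that the backbone from $x$ to $y$ crosses twice. We use Markov's inequality and the chain rule, and display only the factor due to this backbone. If $x$ and $y$ are both inside, it visits $U'$. If both are outside, it visits $U$. If $x$ is inside and $y$ is outside, it makes an inward crossing, and so visits $U'$ and later $U$. Up to powers of $t$, the three cases cost
\[
\frac1{s'^2}\sum_{v\in U'}\Gamma(v)^2,\qquad
\frac1{s^2}\sum_{u\in U}\Gamma(x)\Gamma(y),\qquad
\frac1{s^2s'^2}\sum_{u\in U,\,v\in U'}\Gamma(v)^2\,\Gamma(y).
\]
Each of these is at most $C(s/s')^2\Gamma(x-y)$, as required.

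For (ii), we condition on all backbones. The unexamined edges carry two independent sourceless currents, on subgraphs $\Gc$ and $\Gc'$. Call a cluster of their sum in the middle third \emph{stray} if it contains no backbone vertex. Its edges then belong to both $\Gc$ and $\Gc'$. By switching along a path in the cluster, the probability that $u$ and $v$ lie in the same stray cluster equals the $\Q^{uv}_\Gc\otimes\Q^{uv}_{\Gc'}$ measure of the same event. In particular it is at most $\tau(u-v)^2$.

A stray crossing cluster contains points with $|u|=3s$ and $|v|=s'/2$. After the switch, the exploration of the first current from $u$ stays in this cluster until it has travelled distance $s$. If the cluster has fewer than $M_s$ vertices in $U$, this exploration is $s$-fast. The same argument applies from $v$. By Lemma~\ref{lem:fast} and a union bound over $u,v$, we may assume that every stray crossing cluster has at least $M_s$ vertices in $U$ and $M_{s'/4}$ vertices in $U'$. The conditional probability that one exists is then
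\[
\preceq\frac1{s^2s'^2}\sum_{u\in U,\,v\in U'}\tau(u-v)^2\lesssim(s/s')^2.\qedhere
\]
\end{proof}

\subsection{The volume of a cluster}

The next estimate must not lose any power of $t$ in the exponent.

\begin{lemma}\label{lem:volume}
Let $\rho,z$ be as in Lemma~\ref{lem:regular}, let $x\ne y$, and let $\Cc$ be the cluster of $x$ in $\n+\n'$. Then
\[
\Q^{xy,\varnothing}\Big[\exp\Big(\frac{c\,|\Cc\cap\Lambda_\rho|}{z\rho^2}\Big)\Big]\lesssim\Gamma(x-y).
\]
\end{lemma}

\begin{proof}
Let $G$ be the minimum of the upper bounds on $\tau$ in \eqref{eq:IR} and \eqref{eq:regular}. For a small constant $a$, let
\begin{equation}\label{eq:psi}
\psi(v)=\frac a{z\rho^2}\,(1+|v|/\rho)^{-3}.
\end{equation}
We regard $G$ as a convolution matrix and $\psi$ as a diagonal matrix. By Lemma~\ref{lem:conv},
\begin{equation}\label{eq:3G}
G\psi G\lesssim aG,\qquad(G\psi G\psi G)(v,v)\lesssim a\psi(v).
\end{equation}

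Take two independent Ising configurations $\sigma,\sigma'$ on a vertex set $S$, and let $Y(S)$ be the expectation of $\exp\sum_{v\in S}\psi(v)\sigma_v\sigma'_v$. Let $\la\cdot\ra_\psi$ be the measure on $\Lambda_N$ tilted by this exponential. It is a ferromagnet on two layers. We turn on the coupling between the layers linearly. By the Lebowitz inequality $V_4\ge0$, the derivative of the matrix of two-point functions is entrywise at most this matrix, times the coupling matrix, times this matrix again. Comparison with the corresponding equation bounds the two-point function by $\sum_k(G\psi)^kG$, where $k$ is even within a layer and odd between layers. This remains true if couplings within the layers are reduced.

Give the clusters of $\n+\n'$ independent uniform signs, and let $\omega_v$ be the sign at $v$. By switching, the expectation of $\sigma_x\sigma_yf(\sigma\sigma')$ for two independent copies equals the $\Q^{xy,\varnothing}$ expectation of $f(\omega)$. (It suffices to check this for monomials $f$.) The same holds without sources. We take $f(\omega)=(1+\omega_x)\exp\sum_v\psi(v)\omega_v$. Given $\Cc$, the currents on $\Cc^c$ are independent and sourceless. So, with $\psi(\Cc)=\sum_{v\in\Cc}\psi(v)$,
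\begin{equation}\label{eq:twolayer}
\Q^{xy,\varnothing}\Big[e^{\psi(\Cc)}\frac{Y(\Cc^c)}{Y(\Lambda_N)}\Big]=\la\sigma_x\sigma_y+\sigma'_x\sigma_y\ra_\psi\le2G(x-y).
\end{equation}

To estimate the ratio, we reduce to zero the couplings of the edges which touch $\Cc$. The derivative of $\log Y$ in the coupling of an edge $vv'$ is
\[
2\big(\la\sigma_v\sigma_{v'}\ra_\psi-\la\sigma_v\sigma_{v'}\ra_{\psi=0}\big)\le2\sum_{k\ge2}((G\psi)^kG)(v,v')\lesssim a\psi(v).
\]
Here we applied the comparison above with the actual two-point function in place of $G$, so that the term $k=0$ cancels. At the end, each vertex of $\Cc$ is isolated and contributes $\log\cosh\psi(v)\le\psi(v)^2\le a\psi(v)$. Thus $Y(\Lambda_N)/Y(\Cc^c)\le e^{\psi(\Cc)/2}$ when $a$ is small, and the lemma follows from \eqref{eq:twolayer}.
\end{proof}

\subsection{Mixing for one current}

\begin{proposition}\label{prop:mixing}
Let $m\ge(\log t)^2$, $r\ge L^{1/3}$ and $re^{m^8}\le r'\le L/t$. For each $|x|<r$ there is a probability measure $\mu^x$ on currents, depending only on $x$, $m$ and the annulus $\Ac(r,r')$, with the following property. Let $F$ and $H$ be $[0,1]$-valued functions of the current inside and outside the annulus, respectively. Let $|x'|<r$, and let $Y$ be an odd set of at most seven points in $\{r'<|y|\le L^2\}$. Then
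\begin{equation}\label{eq:mixing}
\Q^{xY}[FH]=\mu^x[F]\,\Q^{x'Y}[H]+O\big(e^{-m}\,W(0Y)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $n\in[m,m+2]$ be an even integer, and set $k=n^5$, $\Theta=e^{m^2}$ and $r_j=r\Theta^{2j}$. Then $r_{2k}\Theta\le r'$. For $1\le j\le2k$, let $\Ac_j=\Ac(r_{j-1},r_j)$, let $\rho_j$ be a regular scale near $r_{j-1}\Theta$, and let $U_j=\{\rho_j/8\le|u|\le\rho_j/4\}$. We write $\operatorname{av}_{u\in U_j}$ for the uniform average.

\smallskip\noindent\emph{Step 1: cutting a current.}
This step follows \cite{AD21}. For $u\in U_j$, let $\Sc_j(u)$ be the set of currents $\m$ whose restriction to $\Ac_j$ has a subcurrent $\mathbf k$ with the following sources: the point $u$, and the sources of $\m|_{\Ac_j}$ on the outer sphere. Define
\[
N_j(\n)=\operatorname{av}_{u\in U_j}\frac{\Q^\varnothing[\n':\n+\n'\in\Sc_j(u)]}{\tau(u)},\qquad N_I=\prod_{j\in I}N_j .
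\]
The variable $N_j$ depends only on $\n|_{\Ac_j}$.

Let $|x|<r_{j-1}$, $r_j<|y|\le L^2$ and $\partial\m=xy$. Then $\m\in\Sc_j(u)$ if and only if $\m$ has a subcurrent with sources $uy$ which vanishes inside $\Ac_j$ and equals $\m$ outside. The complement of this subcurrent has sources $xu$, so $u$ is connected to $x$. By \eqref{eq:regular}, Jensen's inequality and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:moments}
\Q^{xy}[N_j^q]\le(Cq)^q\,\Gamma(y)\qquad(q\ge1).
\end{equation}
Switching along the subcurrent leaves the inside unchanged and exchanges the two currents outside. So for functions $F$ and $H$ of the inside and outside of $\Ac_j$,
\begin{equation}\label{eq:cut}
\Q^{xy,\varnothing}\big[F(\n)H(\n)\mathbf 1_{\Sc_j(u)}\big]=\Q^{xu,uy}\big[F(\n)H(\n')\mathbf 1_{\Sc_j(u)}\big].
\end{equation}

On the right-hand side, $\Sc_j(u)$ occurs whenever $\n$ does not cross $\Ac(\rho_j,r_j)$ and $\n'$ does not cross $\Ac(r_{j-1},\rho_j/10)$. Indeed, we can then take the clusters of $\n$ which meet $\{|v|\ge r_j\}$, together with the clusters of $\n'$ which avoid $\Lambda_{r_{j-1}}$. In each of these two annuli, the relevant current has both sources on the same side. So Lemma~\ref{lem:tame}, with $B=\varnothing$, gives
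\[
\Q^{xu,uy}[\Sc_j(u)^c]\le\Theta^{-1/2}\,\Gamma(u)\Gamma(y).
\]
We remove the indicator from \eqref{eq:cut} by the Cauchy--Schwarz inequality and \eqref{eq:moments}, at a cost $t^C(Cn)^n\Theta^{-1/4}\le\Theta^{-1/5}$. Thus, for $1\le|I|\le n$ and $i=\min I$,
\begin{equation}\label{eq:recursion}
\Q^{xy}[FN_IH]=\operatorname{av}_{u\in U_i}\frac{\Q^{xu}[F]}{\tau(u)}\,\Q^{uy}[N_{I\setminus\{i\}}H]+O(\Theta^{-1/5}\Gamma(y)),
\end{equation}
whenever $x$ and $F$ are inside, and $y$ and $H$ are outside, all the annuli indexed by $I$, and $0\le F,H\le1$.

By \eqref{eq:IR}, $\tau(x-u)=(1+O(\Theta^{-1/2}))\tau(u)$ and $\tau(y-u)=\tau(y)+O(\Theta^{-1/2}\Gamma(y))$. So iteration of \eqref{eq:recursion} with $F=H=1$ gives
\begin{equation}\label{eq:product}
\Q^{xy}[N_I]=\tau(y)+O(\Theta^{-1/6}\Gamma(y))\qquad(0\le|I|\le n).
\end{equation}

\smallskip\noindent\emph{Step 2: approximating the constant $1$.}
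Let $\mathcal J$ be $\{1,\dots,k\}$ or $\{k+1,\dots,2k\}$, let $|x|<r$, and let $y$ lie outside the corresponding annuli. Define $R$ and the coefficients $c_I$ by
\[
R=\binom kn^{-1}\sum_{I\subset\mathcal J,\ |I|=n}\ \prod_{j\in I}(1-N_j)=1-\sum_{I\subset\mathcal J,\ 1\le|I|\le n}c_IN_I .
\]
Then $\sum c_I=1$ and $\sum|c_I|\le2^n$. By \eqref{eq:product}, $|\Q^{xy}[R]|\lesssim2^n\Theta^{-1/6}\Gamma(y)$. We claim that in fact
\begin{equation}\label{eq:R}
\Q^{xy}[|R|]\le e^{-10m}\,\Gamma(y).
\end{equation}

The proof uses a device from the theory of $p$-orthogonal sums \cite{Pisi00}. For real numbers $a_j$, let $p=\sum a_j$ and $S=(\sum a_j^2)^{1/2}$. We have $|\sum a_j^q|\le S^q$ for $q\ge2$, and at most $n^i$ permutations of $n$ points move exactly $i$ points. Since $n$ is even,
\[
\sum_{j_1,\dots,j_n\text{ distinct}}a_{j_1}\cdots a_{j_n}
=\sum_{\pi\in\mathfrak S_n}\operatorname{sgn}(\pi)\prod_{\text{cycles }o\text{ of }\pi}\ \sum_ja_j^{|o|}
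\ge p^n-\sum_{i=1}^n(nS)^i|p|^{n-i}\ge-(2nS)^n .
\]
For the last inequality, consider separately $|p|\ge2nS$ and $|p|<2nS$. With $a_j=1-N_j$ this gives $R\ge-(4nS/k)^n$. By convexity and \eqref{eq:moments}, $\Q^{xy}[S^n]\le k^{n/2}(Cn)^n\Gamma(y)$. Hence
\[
\Q^{xy}[|R|]\le\Q^{xy}[R]+2(Cn^2k^{-1/2})^n\,\Gamma(y),
\]
which proves \eqref{eq:R} because $k=n^5$.

\smallskip\noindent\emph{Step 3: two sources.}
We insert $1=\sum c_IN_I+R$ for the first choice of $\mathcal J$ into $\Q^{xy}[F]$. By \eqref{eq:recursion}--\eqref{eq:R}, there is a number $\nu$, independent of $y$, such that
\[
\Q^{xy}[F]=\nu\,\tau(y)+O(e^{-10m}\Gamma(y))\qquad(r_k<|y|\le L^2).
\]
Fix $y_0$ with $|y_0|=r_k+1$, and let $\mu^x$ be $\Q^{xy_0}$ normalised to a probability measure. By \eqref{eq:DP}, $\nu=\mu^x[F]+O(e^{-9m})$. In particular,
\[
\frac{\Q^{xu}[F]}{\tau(u)}=\mu^x[F]+O(e^{-8m})\qquad(u\in U_j,\ j>k).
\]
Now we insert the same decomposition for the second choice of $\mathcal J$ into $\Q^{xy}[FH]$. By \eqref{eq:recursion}--\eqref{eq:R},
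\[
\Q^{xy}[FH]=\mu^x[F]\sum_Ic_I\operatorname{av}_{u\in U_{\min I}}\Q^{uy}[N_{I\setminus\{\min I\}}H]+O(e^{-5m}\Gamma(y)).
\]
The sum depends on neither $x$ nor $F$. Taking $x=x'$ and $F=1$ identifies it as $\Q^{x'y}[H]$, up to the same error. This proves \eqref{eq:mixing} for $Y=\{y\}$, with error $O(e^{-5m}\Gamma(y))$. The proof allows $H$ to depend on the whole set $\mathcal O$ of edges not in $\Lambda_{r_{2k}}$.

\smallskip\noindent\emph{Step 4: general $Y$.}
Add an independent sourceless current $\n'$, and apply Lemma~\ref{lem:tame} to $\Ac(r_{2k},r')$. Outside an event of measure $\Theta^{-1/2}W(0Y)$, the backbone from $x$ ends at some $y\in Y$ and all other backbones stay in $\mathcal O$. Then $(\n+\n')|_{\mathcal O}$ has a subcurrent with sources $Y\setminus\{y\}$.

We partition according to the first $y$ for which such a subcurrent exists, and switch along one chosen as a function of $(\n+\n')|_{\mathcal O}$. After integrating out the second current, we obtain
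\[
\Q^{xY}[FH]=\sum_{y\in Y}\la\sigma_{Y\setminus\{y\}}\ra\,\Q^{xy}[FH_y]+O(\Theta^{-1/2}W(0Y)).
\]
Here $H_y$ is a $[0,1]$-valued function of the current on $\mathcal O$, and it depends on neither $x$ nor $F$. We apply Step~3 to each term, and resum using the same identity with $x'$ in place of $x$ and $F=1$.
\end{proof}

By Fubini's theorem, \eqref{eq:mixing} can be applied to each current of a pair in turn. It therefore extends to functions $F,H$ of two currents, with the product of the measures $\mu$, and with the product of the two factors $W$ in the error.

\subsection{Two currents: Proof of Theorem~\ref{thm:ope}}

Let $p(b,X)=\la\sigma_0\sigma_b;\sigma_X\ra$. Set $k=\lceil m\rceil$, $r_j=2\ell\exp(j(10m)^8)$ and $\Ac_j=\Ac(r_{j-1},r_j)$. Then $r_{k+1}\le\ell e^{m^{10}}$, and Proposition~\ref{prop:mixing} applies in each $\Ac_j$ with $10m$ in place of $m$. We will prove that, for $b,b'\in\Lambda_\ell$ and for $X,X'$ as in the theorem,
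\begin{equation}\label{eq:det}
\big|p(b,X)p(b',X')-p(b,X')p(b',X)\big|\le e^{-2m}\,W_0(X)W_0(X').
\end{equation}
Since $p(0,X)=0$, we may assume that $b,b'\ne0$.

\smallskip\noindent\emph{Step 1: avoidance is local.}
By switching, $p(b,X)=\Q^{\varnothing,0bX}[0\not\leftrightarrow b]$. On this event, $0$ is connected to a point of $X$. We order $X$, decompose according to the first such point $x$, and switch again. With $\Q_x=\Q^{0x,\,b(X\setminus\{x\})}$,
\begin{equation}\label{eq:avoid}
p(b,X)=\sum_{x\in X}\Q_x[0\not\leftrightarrow b,\ x\not\leftrightarrow x'\text{ for all }x'\in X\text{ before }x].
\end{equation}
We define the following events for the sum of the currents.
\begin{itemize}
\item $B_j$, for $1\le j\le k-1$: the annulus $\Ac_j\cup\Ac_{j+1}$ has at most one crossing cluster.
\item $E$: the annulus $\Ac_1$ has two crossing clusters which are not connected within $\Lambda_{r_1}$.
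\item $F_x$: using only edges not in $\Lambda_{r_{k-1}}$, two crossing clusters of $\Ac_k$ are not connected to each other, and $x$ is not connected to an earlier point of $X$.
\end{itemize}
Suppose that the pair is tame in $\Ac_1,\dots,\Ac_k$. We claim that the event in \eqref{eq:avoid} then coincides with $E\cap F_x\cap\bigcap_jB_j^c$. It is contained in this intersection because $0$ and $b$ are both connected to $X$.

For the converse, tameness implies that each $\Ac_j$ has at most two crossing clusters, each connected to $0$ or $b$. On the intersection there are exactly two, and $B_j^c$ matches those of $\Ac_j$ with those of $\Ac_{j+1}$. This colours the crossing clusters with two colours. Suppose that the colours are connected, and take a shortest path between them. It has no coloured interior vertex, so it crosses no $\Ac_j$. It therefore lies in $\{r_{j-1}<|v|<r_{j+1}\}$ for some $1\le j\le k-1$, or in $\{|v|<r_1\}$, or in $\{|v|>r_{k-1}\}$. These cases contradict $B_j^c$, $E$ and $F_x$ respectively. So the colours are not connected, and hence $0\not\leftrightarrow b$. Finally, on $F_x$, a connection from $x$ to an earlier point would have to join the two crossing clusters of $\Ac_k$, which is impossible. This proves the claim.

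By Lemma~\ref{lem:tame} and inclusion--exclusion,
\begin{equation}\label{eq:IE}
p(b,X)=\sum_{S\subset\{1,\dots,k-1\}}(-1)^{|S|}p_S(b,X)+O(e^{-10m}W_0(X)),\qquad
p_S(b,X)=\sum_{x\in X}\Q_x\Big[E\cap F_x\cap\bigcap_{j\in S}B_j\Big].
\end{equation}

\smallskip\noindent\emph{Step 2: large sets $S$.}
Let $2\le j\le k-2$, and let $\mu^0,\mu^b$ be the measures associated with $\Ac_{j+2}$. Choose a regular scale $\rho$ near $(r_{j+2}r_{j+3})^{1/2}$, and points with $|y|=\rho/8$ and $|a|=r_{j-2}/2$. We use \eqref{eq:mixing}, first in $\Ac_{j+2}$ with $H=1$ and then in $\Ac_{j-1}$ with $F=1$. Up to errors $O(e^{-10m}\Gamma(y)^2)$,
\[
(\mu^0\otimes\mu^b)[B_j]\,\tau(y)^2=\Q^{\{0,y\},\{b,-y\}}[B_j]=\Q^{\{a,y\},\{-a,-y\}}[B_j].
\]
Under the last measure, $B_j$ implies $a\leftrightarrow-a$. So \eqref{eq:U4} and \eqref{eq:tree2} give $(\mu^0\otimes\mu^b)[B_j]\le\eta$.

If $|S|\ge(k-2)/4$, then $S\cap[2,k-2]$ has a subset of at least $k/20$ elements with gaps at least $3$. We keep only the corresponding events $B_j$. We remove them one at a time, starting from the innermost, by \eqref{eq:mixing} in $\Ac_{j+2}$. This gives
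\begin{equation}\label{eq:largeS}
p_S(b,X)\lesssim(\eta^{k/20}+e^{-10m})W_0(X)\lesssim e^{-10m}W_0(X).
\end{equation}

\smallskip\noindent\emph{Step 3: cancellation.}
We substitute \eqref{eq:IE} into the left-hand side of \eqref{eq:det}, and obtain a sum over at most $4^k$ pairs $(S,S')$. Call $j\in[2,k-1]$ \emph{free} if $j-1,j\notin S\cup S'$. If no index is free, then $S$ or $S'$ has at least $(k-2)/4$ elements, and \eqref{eq:largeS} applies.

Otherwise, let $j$ be the first free index, and let $S_<$ and $S_>$ be the parts of $S$ below and above $j$. No event in $p_S$ involves the edges of $\Ac_j$. By \eqref{eq:mixing} with $x'=0$,
\[
p_S(b,X)=f_j(b,S_<)\,h_j(X,S_>)+O(e^{-10m}W_0(X)),
\]
where $0\le f_j\le1$ and $0\le h_j\lesssim W_0(X)$. Let $\tilde S=S_<\cup S'_>$ and $\tilde S'=S'_<\cup S_>$. Then
\[
p_S(b,X)\,p_{S'}(b',X')=p_{\tilde S}(b,X')\,p_{\tilde S'}(b',X)+O\big(e^{-10m}W_0(X)W_0(X')\big).
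\]
The map $(S,S')\mapsto(\tilde S,\tilde S')$ preserves $S\cup S'$ and $|S|+|S'|$, so it is a sign-preserving involution. The main terms therefore cancel. Since $4^ke^{-10m}=o(e^{-2m})$, this proves \eqref{eq:det}.

\smallskip\noindent\emph{Step 4: the coefficient.}
Let $\rho$ be a regular scale near $\ell e^{2m^{10}}$, let $|y|=\rho/8$, and take $X'=\{y,-y\}$. By \eqref{eq:cov} and \eqref{eq:regular}, $0\le p(b,X')\lesssim\tau(y)^2$ for all $b\in\Lambda_\ell$. By \eqref{eq:IR} and \eqref{eq:tree2}, $p(b,X')=(2+O(\eta))\tau(y)^2$ when $\ell/t\le|b|\le\ell$. These points have $K$-measure $1-o(1)$. Hence $\la\Ec_0^K;\sigma_{X'}\ra\ge\frac12\tau(y)^2\succeq W_0(X')$, and
\[
\alpha=\frac{\la\Ec_0^J;\sigma_{X'}\ra}{\la\Ec_0^K;\sigma_{X'}\ra}
\]
obeys $0\le\alpha\lesssim1$. We sum \eqref{eq:det} against $\frac14J(b)K(b')$ and divide by $\la\Ec_0^K;\sigma_{X'}\ra$. This gives \eqref{eq:ope}.

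Finally, let $\alpha'$ be the coefficient at another time within distance $1$. We apply \eqref{eq:ope} at that time to the same set $X'$. By Lemma~\ref{lem:cont}, the two covariances which define $\alpha$ change by at most $t^CL^{-2}\Gamma(y)$ between the two times. Therefore $|\alpha-\alpha'|\preceq e^{-m}+|y|^2/L^2$, so $|\alpha-\alpha'|\le e^{-m/2}$. \qed

\appendix
\section{A convolution estimate}

\begin{lemma}\label{lem:conv}
The functions $G$ and $\psi$ in the proof of Lemma~\ref{lem:volume} obey \eqref{eq:3G}.
\end{lemma}

\begin{proof}
We measure lengths in units of $\rho$ and compare sums with integrals. For $u\in\R^4$, write $[u]=1+|u|$ and $\phi(u)=\phi(|u|)$. Splitting into the regions $|u|\le|v|/2$, $|u-v|\le|v|/2$ and the rest gives
\begin{equation}\label{eq:A1}
\int\phi(u-v)\,(1\vee|u-v|^{-1/4})\,[u]^{-3}\,\mathrm du\lesssim[v]^{-7/8}.
\end{equation}
In particular, $\sum_uG(x-u)\psi(u)\lesssim a$ for every $x$. The function $G$ is nonincreasing in $|x|$, and changes by a bounded factor when $|x|$ is halved. So one of $G(x-u)$ and $G(u-y)$ is at most $CG(x-y)$, and the first bound follows.

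For the second bound, $(G\psi G\psi G)(\rho v,\rho v)\lesssim a^2z\rho^{-2}\mathcal I(v)$, where
\[
\mathcal I(v)=\iint_{|u'|\le|u|}\phi(v-u)\,[u]^{-3}\,\phi(u-u')\,[u']^{-3}\,\phi(u'-v)\,\mathrm du\,\mathrm du' .
\]
Since $z\lesssim1$, it suffices to show that $\mathcal I(v)\lesssim[v]^{-3}$. If $|v|\ge2$, then by \eqref{eq:A1} the region $|u|\le|v|/2$ contributes at most a multiple of
\[
|v|^{-15/4}\int_{|u|\le|v|}[u]^{-31/8}\,\mathrm du\lesssim|v|^{-29/8}.
\]
In all other cases $[u]\gtrsim[v]$, so $[u]^{-3}\lesssim[v]^{-5/2}[u-v]^{-1/2}$. The integral over $u$ is then at most $C[v]^{-5/2}(1\vee|u'-v|^{-1/4})$. By \eqref{eq:A1}, the total is at most $C[v]^{-27/8}$.
\end{proof}

\end{document}
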